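\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\bb}{\mathbf b}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{{\rm d}}

\begin{document}

\title{Ergodic averages of integrable functions and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Birkhoff type ergodic theorem for ball averages on a non-compact connected semisimple Lie group with finite center, or on any of its lattices, holds for all integrable functions and all ergodic actions if and only if the group has Kazhdan's property (T). Without property (T), it still holds for every action with a spectral gap.
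\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a countable group acting ergodically on a probability space $(Y,m)$, and let $\Gamma_T$ be an increasing family of finite subsets of $\Gamma$. For which functions $f$ do the averages
\[
\frac1{|\Gamma_T|}\sum_{\gamma\in\Gamma_T}f(\gamma^{-1}y)
\]
converge almost everywhere to $\int f\,\dd m$? For intervals in $\Z$, Birkhoff's answer is: for all integrable functions. We determine the lattices in semisimple Lie groups for which the same answer is correct.

\subsection{Ergodic theorems for lattices}
Let $\Gamma$ be a lattice in a semisimple Lie group $G$ and let $\Gamma_T$ be its intersection with a Riemannian ball. Boyer, Link and Pittet \cite{BLP} consider the operators
\[
\frac1{|\Gamma_T|}\sum_{\gamma\in\Gamma_T}\varphi(\bb(\gamma))\frac{\pi(\gamma)}{\langle\pi(\gamma)1,1\rangle},
\]
where $\bb(\gamma)$ is the direction of $\gamma$ in the Furstenberg boundary and $\varphi$ is continuous. They prove that \emph{these operators converge weakly when $\pi$ is the boundary representation}; see \cite{BBP} for a recent sequel.

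The model for their theorem is the case where $\pi$ comes from a measure preserving action, so that the denominators are equal to $1$. There one expects pointwise convergence. \emph{For amenable groups it holds for all $f\in L^1$, along tempered F{\o}lner sequences} \cite{Lin}. \emph{For balls in semisimple groups it holds for all $f\in L^p$ with $p>1$.} This is due to Nevo and Stein in rank one and to Margulis, Nevo and Stein in higher rank \cite{NS,MNS}. Gorodnik and Nevo \cite{GN} extended it to lattices. We refer to these works and to the survey \cite{Nev} for precise statements.

\subsection{The endpoint $p=1$ and the counterexamples of Tao and Bowen--Burton}
The proofs just mentioned rely on interpolation and leave the case $p=1$ open. Other methods reach the class $L\log L$ for free groups \cite{Buf} and in rank one \cite{BN}.

What is missing is a maximal inequality of weak type $(1,1)$. \emph{Such an inequality holds on symmetric spaces of non-compact type} \cite{Str} \emph{and on regular trees} (see \cite{NT}), but without amenability it cannot be transferred to actions. Indeed Tao \cite{Tao}, adapting a construction of Ornstein \cite{Orn}, showed that \emph{the pointwise theorem fails in $L^1$ for the free group}. Bowen and Burton \cite{BB} showed that \emph{it fails in $L^1$ for $\mathrm{PSL}_2(\R)$}.

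To our knowledge these are the only cases that have been decided, and the $L^1$ theorem was not known to hold for any non-compact semisimple group or any lattice in such a group.

\subsection{Statement of the main results}
Let $G$ be a non-compact connected semisimple Lie group with finite center. Let $K$ be a maximal compact subgroup, $G=KAN$ an Iwasawa decomposition, $A^+=\exp\mathfrak a^+$ the open Weyl chamber, and $P=MAN$ the minimal parabolic subgroup. Let $\nu$ be the $K$-invariant probability measure on $G/P$. We put $\bb(k_1ak_2)=k_1P$ if $a\in A^+$ and $k_1,k_2\in K$, and $\bb(g)=P$ if $g\notin KA^+K$.

We give $G/K$ the metric defined by the Killing form, denote its origin by $o$, and set
\[
|g|=d(o,go),\qquad B_T=\{g\in G:|g|\le T\}.
\]
Let $\beta_T$ be the normalized Haar measure of $B_T$. If $\Gamma$ is a lattice in $G$, let $\beta_T^\Gamma$ be the uniform probability measure on $\Gamma_T=\Gamma\cap B_T$.

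All actions are Borel actions on standard probability spaces and preserve the measure. For a finite measure $\mu$ on the acting group we write
\[
\pi(\mu)f(y)=\int f(g^{-1}y)\,\dd\mu(g).
\]
We denote by $\pi_0$ the restriction of $\pi$ to the space $L^2_0$ of functions of mean zero. The action has a \emph{spectral gap} if $\pi_0$ has no almost invariant vectors.

\begin{theo}\label{thm:gap}(Pointwise convergence in $L^1$ under a spectral gap.)
Let $\Gamma$ be a lattice in $G$. Suppose that either $G$ or $\Gamma$ acts on $(Y,m)$ with a spectral gap, and let $\omega_T$ be $\beta_T$ or $\beta^\Gamma_T$ accordingly.
\begin{enumerate}
\item There is a constant $C$ such that for all $f\in L^1(Y)$ and $\lambda>0$
\[
m\Bigl\{\sup_{T\ge1}\pi(\omega_T)|f|>\lambda\Bigr\}\le\frac{C\|f\|_1}{\lambda}.
\]
\item For all $f\in L^1(Y)$, all continuous $\varphi$ on $G/P$, and almost all $y$
\[
\lim_{T\to\infty}\int\varphi(\bb(g))f(g^{-1}y)\,\dd\omega_T(g)=\int_{G/P}\varphi\,\dd\nu\int_Yf\,\dd m.
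\]
\end{enumerate}
\end{theo}

\begin{theo}\label{thm:T}(The $L^1$ ergodic theorem characterizes property (T).)
Let $\omega_T$ be either $\beta_T$, or $\beta_T^\Gamma$ for a lattice $\Gamma$ in $G$. The following conditions are equivalent:
\begin{enumerate}
\item $G$ has property (T);
\item for every ergodic action and every $f\in L^1$, the averages $\pi(\omega_T)f$ converge almost everywhere to $\int f\,\dd m$;
\item for every ergodic action, the operator $f\mapsto\sup_{T\ge1}\pi(\omega_T)|f|$ is of weak type $(1,1)$.
\end{enumerate}
If $G$ does not have property (T), there are an ergodic action and a non-negative $f\in L^1$ with $\limsup_{T\to\infty}\pi(\omega_T)f=\infty$ almost everywhere.
\end{theo}

\subsection{Consequences}
Recall that $G$ has property (T) if and only if none of its simple factors is locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, and that property (T) passes to lattices \cite{BHV}.

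Hence \emph{Birkhoff's theorem holds in $L^1$ for every ergodic action of $\mathrm{SL}_n(\R)$ and of $\mathrm{SL}_n(\Z)$ when $n\ge3$, and of $\mathrm{Sp}(n,1)$ and its lattices when $n\ge2$}. On the other hand, \emph{it fails for every real or complex hyperbolic lattice, and for every lattice in $\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\R)$}. Even for these groups it holds in each action with a spectral gap, for instance in the action of a simple group $G$ on $G/\Gamma$.

\subsection{Key points from the proofs and questions}
As in \cite{BLP}, the proof of Theorem~\ref{thm:gap} consists of the identification of the limit on a dense class and of a uniform bound. The first part is standard. We also borrow from \cite{BLP} the use of cones around the barycenter of the Weyl chamber and of the stability of the boundary cocycle.

\subsubsection{The maximal inequality}
Let $E_n$ be the set where the $n$-th average of $f\ge0$ lies between $\lambda$ and $2\lambda$. Start a random path at a point distributed according to $f$, and count the times $n$ at which it lies in $E_n$. The lower bound on $E_n$ controls the first moment of this count. The upper bound and the spectral gap control its second moment. The Cauchy--Schwarz inequality then bounds $\sum_nm(E_n)$ (Theorem~\ref{thm:abstract}). Second moment arguments of this kind are familiar from shrinking target problems \cite{Sul}.

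In higher rank a ball is spread over a window of width $\sqrt T$ in the Weyl chamber. We reproduce this window with a random walk in $A$.

\subsubsection{The counterexamples}
As in \cite{Orn,Tao}, we release pulses of mass with prescribed delays into a slowly mixing system. As in \cite{BB}, the delays come from cusps. Instead of gluing surfaces inductively, we use the cyclic covers of a single arithmetic manifold and write down the whole schedule of pulses at once. This works for all real and complex hyperbolic spaces. It is also quantitative enough to pass to products.

\subsubsection{Questions}
We do not know the largest Orlicz class in which the pointwise theorem holds for all actions of $\mathrm{SL}_2(\R)$. We do not treat balls defined by matrix norms or by word metrics, nor $S$-arithmetic groups. Theorem~\ref{thm:abstract} may be useful in these cases.

\medskip
The letters $c$ and $C$ denote positive constants that may change from line to line, and $A\asymp B$ means $cA\le B\le CA$.

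\section{A maximal inequality from two moments}\label{sec:abstract}

\subsection{Stable and quasi-independent sequences}
In this section $G$ is a unimodular locally compact second countable group with a continuous proper length function $|\cdot|$. We define $B_R$ and $\beta_R$ as above. We write $\delta_g$ for the Dirac mass at $g$ and $\check\mu$ for the image of $\mu$ under inversion, so that $\pi(\check\mu)$ is the adjoint of $\pi(\mu)$.

Given non-negative Borel functions on $G$, we say that $\phi^+$ \emph{majorizes} $\phi$ if $\phi(gv)\le\phi^+(g)$ for all $g\in G$ and $v\in B_1$.

\begin{theo}\label{thm:abstract}(Stability, quasi-independence and decay imply weak type.)
Let $G$ act on $(Y,m)$. Let $(g_n)_{n\ge1}$ be a random sequence in $G$ and let $\mu_n$ be the law of $g_n$. Assume that there are a constant $C_0\ge1$ and probability measures $(\nu_k)_{k\ge0}$ on $G$ such that:
\begin{enumerate}
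\item $\mu_n*\delta_v\le C_0\mu_n$ for all $n\ge1$ and $v\in B_2$;
\item for all $n\ge1$ and $k\ge0$, if $\phi^+$ majorizes $\phi$ and $\psi^+$ majorizes $\psi$, then
\[
\E[\phi(g_n)\psi(g_{n+k})]\le C_0\iint\phi^+(g)\psi^+(gg')\,\dd\mu_n(g)\,\dd\nu_k(g');
\]
\item $\Theta=\sum_{k\ge0}\|\pi_0(\nu_k)\|$ is finite.
\end{enumerate}
Then there is a constant $C$ such that for all non-negative $f\in L^1(Y)$ and all $\lambda>C\|f\|_1$
\[
\sum_{n\ge1}m\{\pi(\check\mu_n)f>\lambda\}\le\frac{C\|f\|_1}\lambda.
\]
\end{theo}

The restriction on $\lambda$ is harmless for the maximal inequality, because $m$ is a probability measure.

\begin{rema}
Suppose $G$ is discrete. Scale the length so that $B_2=\{e\}$; then the first condition is void. The second condition holds for any random walk, with $\nu_k$ the law at time $k$. It also holds for the prefixes of a uniformly distributed infinite reduced word in a free group, with $\nu_k$ the uniform measure on the sphere of radius $k$. In both cases $\|\pi_0(\nu_1)\|<1$ implies the third condition. So convolution powers, and spherical averages on free groups, converge almost everywhere on $L^1$ in every action with $\|\pi_0(\nu_1)\|<1$.
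\end{rema}

\subsection{Proof of Theorem \ref{thm:abstract}}
\begin{proof}
Put $F_n(y)=\pi(\check\mu_n)f(y)=\int f(gy)\,\dd\mu_n(g)$. The first condition gives
\begin{equation}\label{eq:harnack}
F_n(vy)\le C_0F_n(y)\qquad\text{for all }v\in B_2.
\end{equation}
Fix $\lambda>0$ and an integer $n_0$. In what follows all indices lie between $1$ and $n_0$. Let
\[
E_n=\{\lambda<F_n\le2\lambda\},\qquad m_n=m(E_n),\qquad S=\sum_nm_n.
\]
Let $D=\vol(B_2)/\vol(B_1)$ and define
\[
w_n=\pi(\beta_1)1_{E_n},\qquad w_n^+=D\,\pi(\beta_2)1_{E_n}.
\]
For each $y$ the function $g\mapsto w_n^+(g^{-1}y)$ majorizes $g\mapsto w_n(g^{-1}y)$. We have
\[
\int w_n\,\dd m=m_n,\qquad\int w_n^+\,\dd m=Dm_n,\qquad\|w_n^+\|_2\le D\sqrt{m_n}.
\]
By \eqref{eq:harnack},
\begin{equation}\label{eq:level}
\lambda/C_0\le F_n\le2C_0\lambda\qquad\text{on the set }\{w_n^+>0\}.
\end{equation}

Consider the random function $Z(y)=\sum_nw_n(g_n^{-1}y)$. Its first moment satisfies
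\[
\int f\,\E[Z]\,\dd m=\sum_n\langle F_n,w_n\rangle\ge\lambda S/C_0.
\]
The second condition gives, for every $y$,
\[
\E[w_n(g_n^{-1}y)\,w_{n+k}(g_{n+k}^{-1}y)]\le C_0\,\pi(\mu_n)\bigl(w_n^+\cdot\pi(\nu_k)w_{n+k}^+\bigr)(y).
\]
We integrate against $f$ and use \eqref{eq:level}:
\begin{align*}
\int f\,\E[Z^2]\,\dd m&\le2C_0\sum_n\sum_{k\ge0}\langle F_n,\,w_n^+\cdot\pi(\nu_k)w^+_{n+k}\rangle\\
&\le4C_0^2\lambda\sum_n\sum_{k\ge0}\langle w_n^+,\pi(\nu_k)w^+_{n+k}\rangle\\
&\le4C_0^2D^2\lambda\sum_n\sum_{k\ge0}\bigl(m_nm_{n+k}+\|\pi_0(\nu_k)\|\sqrt{m_nm_{n+k}}\bigr)\\
&\le4C_0^2D^2\lambda\,(S^2+\Theta S).
\end{align*}
With $C_1=4C_0^4D^2$, the Cauchy--Schwarz inequality now yields
\[
\lambda S^2\le C_1\|f\|_1(S^2+\Theta S).
\]
As $S$ is finite, $\lambda\ge2C_1\|f\|_1$ implies $S\le2C_1\Theta\|f\|_1/\lambda$. Let $n_0\to\infty$, apply this bound to $\lambda,2\lambda,4\lambda,\dots$, and add. Since each $F_n$ is finite almost everywhere, the theorem follows.
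\end{proof}

\section{Actions with a spectral gap}
We return to the notation of the introduction. Let $r=\dim\mathfrak a$, let $N^-$ be the subgroup opposite to $N$, and let $m_K$ be the Haar probability measure on $K$.

\subsection{A cone around the barycenter and volume estimates}
Let $2\rho$ be the sum of the positive roots with multiplicities. Write $2\rho=\delta\langle H_0,\cdot\rangle$ with $\delta>0$ and $\|H_0\|=1$. The vector $H_0$ lies in $\mathfrak a^+$. Complete it to an orthonormal basis $H_0,e_1,\dots,e_{r-1}$ of $\mathfrak a$. Choose $\kappa>0$ so small that the closed cone
\[
\mathfrak c=\Bigl\{xH_0+\sum_iy_ie_i:\ x\ge0,\ |y_i|\le\kappa x\Bigr\}
\]
is contained in $\mathfrak a^+\cup\{0\}$.

In Cartan coordinates the Haar measure of $G$ is
\[
\dd g=\int_{\mathfrak a^+}m_K*\delta_{\exp H}*m_K\,J(H)\,\dd H,\qquad J(H)\le Ce^{2\rho(H)}.
\]
By \cite[Lemma 5.4]{GO}, as $T\to\infty$
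\begin{equation}\label{eq:vol}
\vol(B_T)\sim c\,T^{(r-1)/2}e^{\delta T}.
\end{equation}
Let $\mathfrak c_T$ be the set of $H=xH_0+y$ with $y\perp H_0$, $\|H\|\le T$, $x\ge T/2$ and $\|y\|\le\kappa x/2$. It is contained in $\mathfrak c$. Every other $H\in\mathfrak a^+$ of norm at most $T$ has $x\le(1-c)T$. Hence
\begin{equation}\label{eq:outside}
\beta_T\bigl(G\setminus K\exp(\mathfrak c_T)K\bigr)\le Ce^{-cT}.
\end{equation}

\subsection{Decay of coefficients}
We use the following theorem \cite{Cow,Moo,CHH}; see also \cite[Chapter 5]{GN}. \emph{If $G$ is simple and the unitary representation $\sigma$ has no almost invariant vectors, then for all $K$-finite vectors $v,w$}
\begin{equation}\label{eq:decay}
|\langle\sigma(g)v,w\rangle|\le C(d_vd_w)^{1/2}e^{-c|g|}\|v\|\|w\|.
\end{equation}
Here $d_v$ is the dimension of the span of $\sigma(K)v$.

\begin{lemma}\label{lem:decay}
Let $G$ be semisimple and let $\sigma$ have no almost invariant vectors. Then \eqref{eq:decay} holds when $g\in\exp\mathfrak c$, $v$ is $K$-fixed and $w$ is $K$-finite.
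\end{lemma}
\begin{proof}
We may assume that $\sigma$ is generated by its $K$-fixed vectors. Then it factors through the product $G_1\times\dots\times G_l$ of the adjoint groups of the non-compact simple factors.

Let $\eta_i$ be the normalized Haar measure of the unit ball of $G_i$. We have $\|\sigma(\eta_1*\dots*\eta_l)\|<1$. The irreducible components of $\sigma$ are tensor products, and on each of them this norm is the product of the norms of the $\eta_i$. Hence $\sigma=\bigoplus_i\sigma_i$ with $\|\sigma_i(\eta_i)\|<1$, so that $\sigma_i|_{G_i}$ has no almost invariant vectors.

Write $g=g_ig'$, with $g_i\in G_i$ and $g'$ in the other factors. Then $|g_i|\ge c|g|$, because $\mathfrak c$ meets the walls only at $0$. The $\sigma_i$-component of $\sigma(g')v$ is fixed by the maximal compact subgroup of $G_i$. Apply \eqref{eq:decay} to $\sigma_i|_{G_i}$.
\end{proof}

\subsection{A random walk in the Weyl chamber}
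Put $\tau=32/(\delta\kappa^2)$. Let $(a_n)_{n\ge0}$ be the random walk in $A$ that starts at $e$ and has steps
\[
\exp\Bigl(\tau H_0+\kappa\tau\sum_{i=1}^{r-1}\pm e_i\Bigr),
\]
with independent fair signs. It stays in $\exp\mathfrak c$. Let $\alpha_n$ be the law of $a_n$.

Let $s$ be the probability measure on $G$ with density proportional to $e^{-(\delta+1)|g|}$. It is bi-$K$-invariant and satisfies
\begin{equation}\label{eq:s}
e^{-(\delta+1)|v|}s\le s*\delta_v\le e^{(\delta+1)|v|}s.
\end{equation}
Let $g$ have law $s$, let each $k_n$ have law $m_K$, and take $g$, the $k_n$ and the walk independent. We define
\[
g_n=ga_nk_n,\qquad\mu_n=s*\alpha_n*m_K.
\]

\begin{prop}\label{prop:hyp}
If $G$ acts with a spectral gap, then $(g_n)$ satisfies the hypotheses of Theorem~\ref{thm:abstract} with $\nu_k=\mu_k$.
\end{prop}
\begin{proof}
For $a\in\exp\mathfrak c$, the operator $\mathrm{Ad}(a)$ has norm at most $1$ on the Lie algebra of $P^-=MAN^-$, and $\mathrm{Ad}(a^{-1})$ has norm at most $1$ on that of $N$.

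\emph{Stability.} Let $|v|\le2$. For $k\in K$ write $kv=pk'$ with $p\in AN^-$ and $k'\in K$. The element $p$ stays in a compact set, and so does $apa^{-1}$. The map $k\mapsto k'$ sends $m_K$ to a measure whose density is given by the Radon--Nikodym cocycle of the boundary, so this density is bounded uniformly in $v$. Now
\[
gakv=g\,(apa^{-1})\,ak',
\]
and \eqref{eq:s} gives $s*\delta_a*m_K*\delta_v\le C\,s*\delta_a*m_K$. Integrate with respect to $\alpha_n$.

\emph{Quasi-independence.} The set $P^-N$ is open. So there is a relatively compact neighborhood $U$ of $e$ such that each $u\in U$ can be written $u=pn$, with $p\in P^-$, $n\in N$, and
\[
|p|\le1,\qquad|apa^{-1}|\le1,\qquad|a^{-1}na|\le1\qquad\text{for all }a\in\exp\mathfrak c.
\]
Fix $a,a'\in\exp\mathfrak c$, $k,k'\in K$ and $u=pn\in U$. By \eqref{eq:s}, replacing $g$ with $g\,apa^{-1}$ changes an integral by a bounded factor. Hence
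\[
\int\phi(gak)\psi(gaa'k')\,\dd s(g)\le C\int\phi(gapk)\psi(gapa'k')\,\dd s(g).
\]
We have $gapa'=gaua'(a'^{-1}na')^{-1}$, and the length is bi-$K$-invariant. So for all $k_1,k_2\in K$ the right hand side is at most
\[
C\int\phi^+(gak_1)\,\psi^+\bigl(gak_1\cdot k_1^{-1}u\cdot a'k_2\bigr)\,\dd s(g).
\]
Average over $k_1,k_2\in K$ and $u\in U$. For each $k_1$, the law of $k_1^{-1}u$ is at most $Cs$. We obtain the bound
\[
C\iint\phi^+(x)\psi^+(xx')\,\dd(s*\delta_a*m_K)(x)\,\dd(s*\delta_{a'}*m_K)(x').
\]
Finally take for $a$ the position of the walk at a given time and for $a'$ a subsequent increment; these are independent.

\emph{Decay.} Since $s=s*m_K$, Lemma~\ref{lem:decay} gives
\[
\|\pi_0(\mu_k)\|\le\|\pi_0(m_K*\alpha_k*m_K)\|\le Ce^{-ck}.\qedhere
\]
\end{proof}

\subsection{Comparison with balls}
\begin{prop}\label{prop:compare}(The walk dominates the balls.)
For every integer $T\ge1$ there is a positive measure $\theta_T$ of mass at most $Ce^{-cT}$ such that
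\[
\beta_T\le C\sum_{n\ge1}e^{-c|T-n\tau|}\check\mu_n+\theta_T.
\]
\end{prop}
\begin{proof}
We may assume that $T$ is large. Since $\beta_T$ is symmetric, it is enough to prove the inequality with $\mu_n$ in place of $\check\mu_n$.

Put $R=T+1$. Then $\beta_T\le C\beta_1*\beta_R$. By \eqref{eq:outside}, the part of $\beta_R$ outside $K\exp(\mathfrak c_R)K$ can be put into $\theta_T$.

Let $H=xH_0+y\in\mathfrak c_R$ and $n=\lfloor x/\tau\rfloor$. Choose integers $l_i\equiv n\bmod2$ with $|y_i-\kappa\tau l_i|\le\kappa\tau$. Then $|l_i|\le n$, so
\[
H'=n\tau H_0+\kappa\tau\sum_il_ie_i
\]
is a possible value of $\log a_n$. As $\|H-H'\|\le C$, we have
\[
\beta_1*m_K*\delta_{\exp H}*m_K\le C\,s*\delta_{\exp H'}*m_K.
\]
The vectors $H$ that give a fixed pair $(n,l)$ form a set of bounded volume. So it remains to prove
\begin{equation}\label{eq:weights}
\frac{J(H)}{\vol(B_R)}\le Ce^{-\delta(R-x)/2}\,\alpha_n(\{\exp H'\}).
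\end{equation}

From $x^2+\|y\|^2\le R^2$ we get $R-x\ge\|y\|^2/2R$. By \eqref{eq:vol}, the left hand side of \eqref{eq:weights} is at most
\[
CR^{-(r-1)/2}\,e^{-\delta(R-x)/2}\,e^{-\delta\|y\|^2/4R}.
\]
We have $n\tau\le R\le4n\tau$ and $\|y\|^2\ge\kappa^2\tau^2\|l\|^2/2-C$. By the choice of $\tau$, this gives $\delta\|y\|^2/4R\ge\|l\|^2/n-C$.

On the other hand, Stirling's formula shows that a sum of $n$ fair signs takes the value $l_i$ with probability at least $(2n)^{-1/2}e^{-l_i^2/n}$. Therefore
\[
\alpha_n(\{\exp H'\})\ge(2n)^{-(r-1)/2}e^{-\|l\|^2/n},
\]
and \eqref{eq:weights} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap} for $G$}
\begin{proof}
\emph{The maximal inequality.} Let $f\ge0$, $F_n=\pi(\check\mu_n)f$ and $\lambda>C\|f\|_1$. Let $T$ be an integer and let $C'$ be a large constant. By Proposition~\ref{prop:compare}, if $\pi(\beta_T)f(y)>C'\lambda$, then either $\pi(\theta_T)f(y)>\lambda$, or
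\[
F_n(y)>\lambda e^{c|T-n\tau|/2}\quad\text{for some }n.
\]
For given $n$ and $j$, at most four integers $T$ satisfy $j\le|T-n\tau|<j+1$. Theorem~\ref{thm:abstract} and Proposition~\ref{prop:hyp} therefore give
\begin{align*}
\sum_{T=1}^\infty m\{\pi(\beta_T)f>C'\lambda\}&\le\frac{C\|f\|_1}\lambda+4\sum_{j\ge0}\sum_{n\ge1}m\{F_n>\lambda e^{cj/2}\}\\
&\le\frac{C\|f\|_1}\lambda.
\end{align*}
Since $\beta_T\le C\beta_{\lceil T\rceil}$ for real $T\ge1$, the first assertion follows.

\emph{The limit.} By the maximal inequality and density, we may assume that $f$ is bounded and $\varphi$ is $K$-finite. Let $\beta_T^\varphi=(\varphi\circ\bb)\beta_T$. This measure has total mass $\int\varphi\,\dd\nu$, and it is an average of the measures $(\varphi m_K)*\delta_{\exp H}*m_K$.

Lemma~\ref{lem:decay} and \eqref{eq:outside} give $\|\pi_0(\beta_T^\varphi)\|\le Ce^{-cT}$. By the Borel--Cantelli lemma, $\pi(\beta_T^\varphi)f$ converges almost everywhere to the stated limit along the multiples of any $\epsilon>0$. By \eqref{eq:vol}, it varies by $O(\epsilon)+o(1)$ between consecutive multiples. Let $\epsilon\to0$ along a sequence.
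\end{proof}

\subsection{Proof of Theorem \ref{thm:gap} for lattices}
We use two standard facts. \emph{The representation $L^2_0(G/\Gamma)$ has no almost invariant vectors} \cite{BC}. Consequently, \emph{if a representation of $\Gamma$ has no almost invariant vectors, neither has the induced representation of $G$} \cite[Chapter III, \S1]{Mar}.

\begin{proof}
Let $\Gamma$ act on $(Y,m)$ with a spectral gap. Let $\widetilde Y$ be the quotient of $G\times Y$ by the relation $(g\gamma,y)\sim(g,\gamma y)$, with its invariant probability measure. By the two facts above, $G$ acts on $\widetilde Y$ with a spectral gap.

Let $0<\epsilon\le1$, and let $U\subset B_\epsilon$ be a symmetric open neighborhood of $e$ with $U^2\cap\Gamma=\{e\}$. For $f\in L^1(Y)$ put $F[u,y]=f(y)$ if $u\in U$, and $F=0$ elsewhere. With $V=\vol(G/\Gamma)$ we have $\int F=\vol(U)V^{-1}\int f$. For $u\in U$ and any bounded Borel function $\phi$ of compact support,
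\begin{equation}\label{eq:unfold}
\int_G\phi(g)F(g^{-1}[u,y])\,\dd g=\sum_{\gamma\in\Gamma}f(\gamma^{-1}y)\int_U\phi(u\gamma v^{-1})\,\dd v.
\end{equation}
In particular, if $f\ge0$,
\begin{multline}\label{eq:sandwich}
\int_{B_{T-2\epsilon}}F(g^{-1}[u,y])\,\dd g\le\vol(U)\sum_{\gamma\in\Gamma_T}f(\gamma^{-1}y)\\
\le\int_{B_{T+2\epsilon}}F(g^{-1}[u,y])\,\dd g.
\end{multline}

Apply the theorem for $G$, use \eqref{eq:vol}, and let $\epsilon\to0$. We find that
\[
\frac1{\vol(B_T)}\sum_{\gamma\in\Gamma_T}f(\gamma^{-1}y)\longrightarrow\frac1V\int f\,\dd m
\]
for almost every $y$. For $f=1$ this is the well-known asymptotic formula
\begin{equation}\label{eq:count}
|\Gamma_T|\sim\vol(B_T)/V,
\end{equation}
which is thus valid for every lattice. This proves the second assertion for $\varphi=1$. The first assertion follows from the right hand inequality in \eqref{eq:sandwich} with a fixed $U$.

For general $\varphi$ we may assume that $f$ is bounded. The proportion of $\Gamma_T$ lying outside $K\exp(\mathfrak c)K$ tends to zero \cite[Section 3.5]{BLP}. Let $\eta>0$. By the strong wave front lemma \cite[Theorem 2.1]{GO}, if $U$ is small then
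\[
|\varphi(\bb(u\gamma v^{-1}))-\varphi(\bb(\gamma))|\le\eta
\]
for all $u,v\in U$ and all long enough $\gamma\in K\exp(\mathfrak c)K$. Take $\phi=(\varphi\circ\bb)1_{B_T}$ in \eqref{eq:unfold}. The right hand side differs from
\[
\vol(U)\sum_{\gamma\in\Gamma_T}\varphi(\bb(\gamma))f(\gamma^{-1}y)
\]
by at most $C(\eta+\epsilon+o(1))\vol(U)|\Gamma_T|$, with $C$ independent of $U$. Apply the theorem for $G$ to the left hand side, and let $\epsilon,\eta\to0$.
\end{proof}

\section{Groups without property (T)}
Let $H$ be the adjoint group of $\mathrm{SO}_0(n,1)$ or of $\mathrm{SU}(n,1)$, with $n\ge2$. This covers $\mathrm{SU}(1,1)$, which is locally isomorphic to $\mathrm{SO}_0(2,1)$.

Until Subsection~\ref{sub:end}, the symbols $K,A,N,o,B_R,\beta_R$ refer to $H$. Let $X=H/K$ and let $h$ be its growth rate, so that $\vol(B_R)\asymp e^{hR}$ for $R\ge1$. Parametrize $A$ so that $p_t=a_to$ is the unit speed geodesic that converges, as $t\to+\infty$, to the boundary point fixed by $N$. We refer to \cite{Rag} for cusps, neat subgroups and lattices in nilpotent groups.

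\subsection{A cohomology class that vanishes on a cusp}
\begin{lemma}\label{lem:lattice}
There are a neat arithmetic lattice $\Lambda$ in $H$, a surjective homomorphism $\chi:\Lambda\to\Z$, and a smooth function $\xi:X\to\R$ such that:
\begin{enumerate}
\item $\Lambda_\infty=\Lambda\cap N$ is a lattice in $N$, and $\chi$ vanishes on it;
\item $\xi(\gamma x)=\xi(x)+\chi(\gamma)$ for all $\gamma\in\Lambda$, and $|\nabla\xi|\in L^2(\Lambda\backslash X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\mathrm{PSL}_2(\R)$ and $\mathrm{PSL}_2(\mathbf C)$ there is a non-uniform arithmetic lattice with a non-zero homomorphism to $\Z$ that vanishes on all unipotent elements. In the first case take the commutator subgroup of the modular group, which uniformizes a once-punctured torus. In the second take a Bianchi group with non-zero cuspidal cohomology \cite{GS}.

In the other cases let $\mathbf H$ be the special orthogonal group of the rational form $2x_0x_n+x_1^2+\dots+x_{n-1}^2$, or the special unitary group of the analogous Hermitian form over $\Q(\sqrt{-1})$. We take for $N$ the unipotent radical of the stabilizer of the first coordinate axis. \emph{Some subgroup of finite index in $\mathbf H(\Z)$ has positive first Betti number.} This is due to Millson in the orthogonal case \cite{Mil,Lub} and to Shimura in the unitary case \cite{Shi}.

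Let $W$ be the space of homomorphisms from subgroups of finite index in $\mathbf H(\Z)$ to $\Q$, two of them being identified if they agree on a subgroup of finite index. Then $W\ne0$, and $\mathbf H(\Q)$ acts on $W$ by conjugation. Restriction to $N$ gives a linear map from $W$ to the finite dimensional space $\mathrm{Hom}(N(\Q),\Q)$. We claim that this map is not injective.

Suppose it is. Then $\dim W<\infty$, so the kernel of the action on $W$ is a normal subgroup of $\mathbf H(\Q)$ that contains a subgroup of finite index in $\mathbf H(\Z)$. Conjugating by the dilations $\mathrm{diag}(t,1,\dots,1,t^{-1})$, we see that the kernel contains $N(\Q)$ and $N^-(\Q)$. So it contains the image of a rational $\mathrm{SL}_2$, and hence a dilation with $t>1$. But this dilation acts on $\mathrm{Hom}(N(\Q),\Q)$ by a scalar different from $1$. Injectivity forces $W=0$, a contradiction. We take a non-zero element of the kernel of the restriction map.

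In all cases, passing to a neat subgroup of finite index and rescaling gives $\Lambda$ and $\chi$ with the first property.

The stabilizer of any cusp of $\Lambda$ is a lattice in a conjugate $N'$ of $N$. The restriction of $\chi$ to it extends to a continuous homomorphism $\chi':N'\to\R$. On a horoball at this cusp, define $\xi$ to be $\chi'$ of the horospherical coordinate. Extend $\xi$ equivariantly, using a partition of unity on the compact part.

To check integrability, rescale the metric so that the maximal curvature is $-1$. At depth $t$ in the cusp we have $|\nabla\xi|\le Ce^t$, because $\chi'$ vanishes on $[N',N']$. The cross-section at depth $t$ has volume $O(e^{-(n-1)t})$ in the real case and $O(e^{-2nt})$ in the complex case. So $\nabla\xi$ is square integrable unless $H$ is $\mathrm{PSL}_2(\R)$ or $\mathrm{PSL}_2(\mathbf C)$. In those two cases $\chi'=0$.
\end{proof}

We conjugate $\Lambda$ by an element of $A$ so that the orbit $\Lambda o$ avoids the open horoball bounded by $No$. We will use the standard count in a cusp: there is a constant $d_0$ such that for all $t\ge0$ and $d\ge d_0$
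\begin{equation}\label{eq:cusp}
\bigl|\{\eta\in\Lambda_\infty:d(p_t,\eta p_t)\le d\}\bigr|\asymp e^{ht+hd/2}.
\end{equation}

\subsection{Counting lattice points and horoballs in cyclic covers}
For an integer $L\ge2$ let $\Lambda_L=\chi^{-1}(L\Z)$. For $S\subset\Z$ and $s\ge0$ put
\begin{align*}
D_s(S)&=e^{-hs}\,\bigl|\{\gamma\in\Lambda:|\gamma|\le s,\ \chi(\gamma)\in S\}\bigr|,\\
D^\infty_s(S)&=e^{-hs}\,\bigl|\{\gamma\Lambda_\infty:\gamma\in\Lambda,\ |\gamma|\le s,\ \chi(\gamma)\in S\}\bigr|.
\end{align*}
We have $D_s^\infty\le D_s\le C$. Both are additive in $S$, because $\chi$ is constant on the cosets of $\Lambda_\infty$.

\begin{prop}\label{prop:diffusion}(The class $\chi$ diffuses.)
There are constants $c,C$, depending only on $\Lambda$ and $\chi$, such that:
\begin{enumerate}
\item $D_s(\{i:|i|>\ell\})\le Cs/\ell^2$ for all $s,\ell\ge1$;
\item $D^\infty_s(S)\ge c/L$ whenever $L\ge2$, $S$ is a residue class modulo $L$, and $s\ge CL^2\log L$.
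\end{enumerate}
\end{prop}
\begin{proof}
Fix a small relatively compact neighborhood $U\subset B_1$ of $e$ that injects into $\Lambda\backslash H$ and into $H/\Lambda$.

(1) Let $\omega(\Lambda x)$ be the derivative of $\xi(xa_to)$ at $t=0$. This is a $K$-finite vector of $L^2(\Lambda\backslash H)$, and its $K$-average is zero. By \eqref{eq:decay} its correlations under $a_t$ decay exponentially. Since $\xi(xa_so)-\xi(xo)=\int_0^s\omega(\Lambda xa_t)\,\dd t$, we obtain
\[
\int_{\Lambda\backslash H}|\xi(xgo)-\xi(xo)|^2\,\dd x\le C|g|
\]
for $g=a_s$, and then for all $g$ by $K$-invariance.

Integrate over $g\in B_{s+2}$, and keep only the pairs with $x\in U$ and $xg\in\gamma U$ for some $\gamma\in\Lambda$ with $|\gamma|\le s$. For such a pair, $\xi(xgo)-\xi(xo)=\chi(\gamma)+O(1)$. Hence
\[
\sum_{|\gamma|\le s}\chi(\gamma)^2\le Cse^{hs},
\]
and the first assertion follows from Chebyshev's inequality.

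(2) \emph{Step 1: the Laplacian of $\Lambda_L\backslash X$ has a gap of size at least $c/L^2$.} The space $L^2(\Lambda_L\backslash X)$ is the sum, over the $L$-th roots of unity $\zeta$, of the spaces of functions with $f(\gamma x)=\zeta^{\chi(\gamma)}f(x)$. For $\zeta=1$ we use the spectral gap of $\Lambda\backslash X$.

Let $\zeta\ne1$, and let $f$ have norm $1$ and small energy $\mathcal E=\int|\nabla f|^2$ over $\Lambda\backslash X$. The function $|f|$ is $\Lambda$-invariant and has energy at most $\mathcal E$. So it is close in $L^2$ to a constant, and $\|f\|_{L^2(B)}\ge c$ on a fixed small ball $B$. Fix $\gamma$ with $\chi(\gamma)=1$. The Poincar\'e inequality on a fixed ball containing $B\cup\gamma B$ gives
\[
c\,|\zeta-1|\le\|f\circ\gamma-f\|_{L^2(B)}\le C\sqrt{\mathcal E}.
\]
Thus $\mathcal E\ge c/L^2$.

\emph{Step 2: lattice points.} The spherical function with eigenvalue $h^2/4-z^2$ is bounded at distance $s$ by $C(1+s)e^{(|\mathrm{Re}\,z|-h/2)s}$ \cite{GV}. By Step 1, on $H/\Lambda_L$ we therefore have
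\[
\|\pi_0(\beta_s)\|\le C(1+s)e^{-cs/L^2}.
\]
Let $S=\chi(\gamma_0)+L\Z$. Pair $\pi(\beta_s)1_{U\Lambda_L}$ with $1_{U\gamma_0\Lambda_L}$ and unfold. With $V=\vol(H/\Lambda)$ we get
\begin{multline*}
\sum_{\chi(\gamma)\in S}\vol\{(u,v)\in U^2:u\gamma v^{-1}\in B_s\}\\
=\frac{\vol(B_s)\vol(U)^2}{LV}\bigl(1+O(L\|\pi_0(\beta_s)\|)\bigr).
\end{multline*}
The left hand side lies between $\vol(U)^2e^{h(s-2)}D_{s-2}(S)$ and $\vol(U)^2e^{h(s+2)}D_{s+2}(S)$. Hence there is a constant $C_1$ such that
\begin{equation}\label{eq:equi}
D_s(S)\asymp1/L\qquad\text{for }s\ge C_1L^2\log L.
\end{equation}

\emph{Step 3: horoballs.} Let $\gamma$ have minimal length in its coset $\gamma\Lambda_\infty$. Let $\bar x$ be the point of the horosphere $No$ closest to $x=\gamma^{-1}o$. As $\Lambda_\infty$ is cocompact in $N$, we have $d(x,\bar x)\ge|\gamma|-C$. The horoball is convex and $x$ is not in its interior. So by hyperbolicity, for $\eta\in\Lambda_\infty$,
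\[
|\gamma\eta|=d(x,\eta o)\ge|\gamma|+d(\bar x,\eta o)-C.
\]
By \eqref{eq:cusp}, the coset has at most $Ce^{h(s-|\gamma|)/2}$ elements of length at most $s$. Grouping the cosets by their minimal length, we find
\[
D_s(S)\le C\sum_{0\le d\le s}e^{-hd/2}D^\infty_{s-d}(S),
\]
where $d$ runs over the integers.

Let $s\ge C_2L^2\log L$, with $C_2\ge2C_1$ large. The terms with $d>s/2$ contribute at most $Ce^{-hs/4}$, which is a small multiple of $1/L$. By \eqref{eq:equi}, the terms with $d_1<d\le s/2$ contribute at most $Ce^{-hd_1/2}/L$. For a large constant $d_1$, the terms with $d\le d_1$ must therefore contribute at least $c/L$. Since $D^\infty_{s-d}(S)\le e^{hd}D_s^\infty(S)$, the second assertion follows.
\end{proof}

\subsection{Delayed pulses}
\begin{prop}\label{prop:pulses}
There are constants $c,C$ with the following property. For every integer $k\ge1$ there are a power $L$ of $2$ and a function $F\ge0$ on $H/\Lambda_L$ with $\|F\|_1\le C$ such that, for all $y$ in a set of measure at least $c$, there is $t\ge k$ with
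\[
\pi(\beta_R)F(y)\ge ck\qquad\text{for all }R\in[t,t+\sqrt t\,].
\]
\end{prop}
\begin{proof}
\emph{The schedule.} Let $q$ be a power of $2$ that is large in terms of $k$. The constants below depend neither on $k$ nor on $q$. For $j\ge1$ put
\[
L_j=q^{k+j},\qquad T_j=qL_j^2,
\]
and let $L=L_k$. For $i\in\Z$ and $1\le j\le k$, let $b_j(i)=0$ if the residue of $i$ modulo $L_j$ lies in $[0,L_j/2)$, and let $b_j(i)=1$ otherwise. Write $b=(b_1,\dots,b_k)$.

Since $q$ is even, prescribing $b_1,\dots,b_j$ selects exactly $2^{-j}L_j$ residue classes modulo $L_j$. For $w\in\{0,1\}^k$ put
\[
t_w=\sum_jw_jT_j,
\]
and write $t(i)=t_{b(i)}$.

\emph{The function.} We identify $K$-invariant functions on $H/\Lambda_L$ with functions on $\Lambda_L\backslash X$. Then $\pi(\beta_R)$ is the average over balls of radius $R$ in $X$. Let
\[
F(x)=\bigl|\{\gamma\in\Lambda:d(x,\gamma p_{t(\chi(\gamma))})\le1\}\bigr|.
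\]
This function is $\Lambda_L$-invariant. By unfolding, its mean over $\Lambda_L\backslash X$ equals $\vol(B(o,1))/\vol(\Lambda\backslash X)$.

\emph{The set.} Call $i$ \emph{good} if $b_j(i)=1$ for at least $k/2$ indices $j$ and if, for every $j\le k$, the distance from $i$ to $(L_j/2)\Z$ exceeds $q^{-1/4}L_j$. For large $q$, at least a third of the residues modulo $L$ are good.

Choose $\gamma_i\in\Lambda$ with $\chi(\gamma_i)=i$. For a fixed small $\epsilon\le1$, the balls $B(\gamma_io,\epsilon)$ with $i$ good fill a proportion at least $c$ of $\Lambda_L\backslash X$. For good $i$ we have $T_1\le t(i)\le2T_k$, and so
\[
\sqrt{t(i)}\le\sqrt{2q^{4k+1}}\le T_1.
\]
It is therefore enough to bound $\pi(\beta_R)F(x)$ from below when $i$ is good, $x\in B(\gamma_io,\epsilon)$ and $t(i)\le R\le t(i)+T_1$.

\emph{The contribution of one pulse.} For $w\in\{0,1\}^k$ put
\[
S_w=\{\ell\in\Z:b(i+\ell)=w\},\qquad s_w=R-t_w-d_0-2.
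\]
Let $\gamma\in\Lambda$ satisfy $|\gamma|\le s_w$ and $\chi(\gamma)\in S_w$. Let $\eta\in\Lambda_\infty$ satisfy $d(p_{t_w},\eta p_{t_w})\le d_0$. Since $\chi(\eta)=0$, we have $t(\chi(\gamma_i\gamma\eta))=t_w$. Moreover the unit ball around $\gamma_i\gamma\eta\,p_{t_w}$ is contained in $B(x,R)$.

By \eqref{eq:cusp} there are at least $ce^{ht_w}$ choices of $\eta$. Different cosets $\gamma\Lambda_\infty$, and different $w$, give different elements $\gamma\eta$. Hence
\begin{equation}\label{eq:pulses}
\pi(\beta_R)F(x)\ge c\sum_{w:\,s_w\ge0}D^\infty_{s_w}(S_w).
\end{equation}

\emph{The contribution of one scale.} Fix $j$ with $b_j(i)=1$. Consider the $2^{j-1}$ words $w$ such that $w_j=0$ and $w_l=b_l(i)$ for all $l>j$. For large $q$, each of them satisfies
\[
T_j/2\le s_w\le3T_j.
\]
Since $i$ is good, adding to $i$ an integer $\ell$ with $|\ell|\le q^{-1/4}L_{j+1}$ does not change $b_l$ for $l>j$. So $S_w$ contains all the integers of that size in a union of $2^{-j}L_j$ residue classes modulo $L_j$.

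For large $q$ we have $T_j/2\ge CL_j^2\log L_j$. Both parts of Proposition~\ref{prop:diffusion} apply and give
\[
D^\infty_{s_w}(S_w)\ge c\,2^{-j}-\frac{CT_j}{q^{-1/2}L_{j+1}^2}=c\,2^{-j}-Cq^{-1/2}\ge c\,2^{-j-1},
\]
again for large $q$. These words therefore contribute at least $c$ to \eqref{eq:pulses}.

Different indices $j$ give disjoint sets of words, because $j$ is the largest index at which $w$ differs from $b(i)$. There are at least $k/2$ admissible indices, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:T}}\label{sub:end}
If $G$ has property (T), every ergodic action of $G$ or of $\Gamma$ has a spectral gap, and Theorem~\ref{thm:gap} gives conditions (2) and (3). It remains to prove the last assertion, which contradicts both of them.

\begin{proof}
Suppose $G$ does not have property (T). Then it maps onto a group $H$ as above, and $G/K=X\times X'$ as a Riemannian product. From now on $\beta_T$ and $B_T$ refer to $G$, and $\beta_R^H$ refers to $H$.

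Let $Y$ be the inverse limit of the spaces $H/\Lambda_L$, where $L$ runs over the powers of $2$. The group $H$ acts ergodically on $Y$, and $G$ acts through $H$. The image of $\Gamma$ in $H$ is unbounded, so $\Gamma$ also acts ergodically, by the Howe--Moore theorem.

\emph{Step 1: from $H$ to $G$.} We claim that for large $k$ the function $F=F_k$ of Proposition~\ref{prop:pulses} satisfies
\begin{equation}\label{eq:big}
\sup_{T\ge1}\pi(\beta_T)F_k\ge ck\quad\text{on a set of measure at least }c.
\end{equation}
This is clear if $X'$ is a point. Otherwise $X'$ has rank $r-1$, and its growth rate $\delta'>0$ satisfies $\delta^2=h^2+\delta'^2$.

Given a large $t$, put $T=\delta t/h$. The image of $\beta_T$ in $H$ has a density that is a decreasing function of $R=|g|$. By \eqref{eq:vol}, applied to $X'$ and to $G/K$, for $t\le R\le t+\sqrt t$ this density is comparable to
\[
t^{-1/2}\exp\bigl(\delta'\sqrt{T^2-R^2}-\delta T\bigr).
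\]
The function $R\mapsto hR+\delta'\sqrt{T^2-R^2}$ attains its maximum $\delta T$ at $R=t$, and its second derivative is $O(1/t)$ on this interval. So the density is at least $ct^{-1/2}e^{-h\max(R,t)}$ for all $R\le t+\sqrt t$. It follows that the image of $\beta_T$ dominates
\[
c\,t^{-1/2}\int_t^{t+\sqrt t}\beta^H_R\,\dd R,
\]
which proves \eqref{eq:big}.

\emph{Step 2: divergence for $G$.} Regard the $F_k$ as functions on $Y$ and put
\[
F=\sum_kk^{-2}F_{k^3}\in L^1(Y).
\]
A set of measure at least $c$ lies in infinitely many of the sets \eqref{eq:big} with index $k^3$. On it, $\sup_{T\ge1}\pi(\beta_T)F=\infty$.

The set where this supremum is infinite is $G$-invariant, because $gB_T\subset B_{T+|g|}$ and by \eqref{eq:vol}. So it has full measure. The supremum over any bounded range of $T\ge1$ is finite almost everywhere. Hence $\limsup_{T\to\infty}\pi(\beta_T)F=\infty$ almost everywhere.

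\emph{Step 3: divergence for $\Gamma$.} Normalize the Haar measure so that $\vol(G/\Gamma)=1$. Choose a Borel set $\Omega\subset B_{R_0}$ of volume $9/10$ that injects into $G/\Gamma$, and put
\[
f(y)=\int_\Omega F(vy)\,\dd v.
\]
Then $f\in L^1(Y)$. For $u\in\Omega$ define
\[
I_T(u,y)=\int_{B_T}1_{\Omega\Gamma}(g^{-1}u)\,F(g^{-1}y)\,\dd g.
\]
Writing $g=u\gamma v^{-1}$ with $v\in\Omega$ and $\gamma\in\Gamma$, we obtain
\begin{equation}\label{eq:transfer}
I_T(u,y)\le\sum_{\gamma\in\Gamma_{T+2R_0}}f(\gamma^{-1}u^{-1}y).
\end{equation}

For every $g$, the set of $u\in\Omega$ with $g^{-1}u\in\Omega\Gamma$ has volume at least $8/10$. Also $I_T(u,y)\le\int_{B_T}F(g^{-1}y)\,\dd g$. Hence, for almost every $y$ and every $T$, the inequality
\[
I_T(u,y)\ge\frac12\int_{B_T}F(g^{-1}y)\,\dd g
\]
holds on a set of $u$ of volume at least $3/10$.

For almost every $y$ choose $T_j\to\infty$ with $\pi(\beta_{T_j})F(y)\to\infty$. A set of $u$ of volume at least $3/10$ satisfies the last inequality for infinitely many $T_j$. For these $u$, \eqref{eq:transfer} and \eqref{eq:count} show that $\limsup_T\pi(\beta_T^\Gamma)f(u^{-1}y)=\infty$.

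By Fubini's theorem, $\limsup_T\pi(\beta^\Gamma_T)f=\infty$ on a set of positive measure. This set is $\Gamma$-invariant, so it has full measure.
\end{proof}

\end{document}
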